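\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Asymptotics of cube packings]{Helical packings and the sub-leading asymptotics of symplectic cube packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second term in the number of disjoint unit cubes that embed in a large symplectic manifold. For every compact symplectic $4$-manifold $X$, with or without boundary, the dilate $rX$ contains $r^2\vol(X)-O(r^{7/8})$ such cubes. The perimeter term of order $r$, which is present in lattice packings and in the asymptotics of ECH capacities, is therefore absent. The term of order $r^{n-1}$ is likewise absent for closed rational symplectic manifolds of any dimension $2n\geq4$. In contrast, a K\"ahler packing of a polarised manifold $(Y,L)$ by cubes of size greater than one has at most $h^0(K_Y+L)$ members. Hence the symplectic and K\"ahler cube packing problems have different answers whenever $K_Y\cdot L^{n-1}<0$, and the analogue of Nagata's conjecture for cubes is false.
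\end{abstract}
\maketitle

\section{Introduction}

Our results come in two halves. The packing theorems are stated in \S\ref{sec:symp}, and in \S\ref{sec:alg} we compare them with what complex geometry allows.

\subsection{Symplectic perspective}\label{sec:symp}

How many disjoint unit cubes embed symplectically in a given region of phase space? Fefferman and Phong proposed this number as a geometric count of quantum states \cite{fp,fef}. As Latschev--McDuff--Schlenk recall \cite{lms}, the question was one of the original motivations for symplectic packing.

Much more is known about balls than about cubes. Biran \cite{bir} showed that any sufficiently large number of equal balls fills the whole volume of a closed rational symplectic $4$-manifold. Edtmair \cite{edt} extended this \emph{packing stability} to all compact connected symplectic $4$-manifolds with smooth boundary. It can fail when the boundary is wild \cite{ch,edt}. These theorems rest on the correspondence between balls and blowups, and no such reduction is known for cubes. Entov--Verbitsky \cite{ev} obtained full packings of irrational K\"ahler tori by equal polydisks. For a target as simple as the $4$-ball, however, we know of no earlier cube packing whose wasted volume has smaller order than that of the lattice packing.

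We fix some notation. For $\Omega\subseteq\R^2_{\geq0}$ the \emph{toric domain} $X_\Omega\subseteq\C^2$ is the preimage of $\Omega$ under $(\pi|z_1|^2,\pi|z_2|^2)$. Examples are the ball $B(c)$, the ellipsoid $E(a,b)$ and the polydisk $P(a,b)$. Convex and concave toric domains are understood as in \cite{wor}; in particular they are compact. We write $rX$ for $(X,r\omega)$ and $\vol(X)=\int_X\omega^n/n!$. For $a\geq1$ set
$$N_a(X):=\max\{N:\text{$N$ disjoint copies of $P(1,a)$ embed symplectically in the interior of $X$}\}.$$
We write $N(X)=N_1(X)$, and use the same symbol in higher dimensions for the unit cube $P(1,\dots,1)$.

Each lattice square in $r\Omega$ carries an open unit cube in $rX_\Omega$. This gives $\binom{\lfloor c\rfloor}{2}\leq\frac12c^2-\frac12c$ cubes in $B(c)$. If $\Omega$ lies under a smooth decreasing graph of nonzero curvature with intercepts $a(\Omega)$ and $b(\Omega)$, it gives
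$$r^2\vol(X_\Omega)-\tfrac12\big(a(\Omega)+b(\Omega)\big)r+o(r)$$
cubes.

The second coefficient has symplectic meaning. The ECH capacities $c_k$ have error terms $e_k(X)=c_k(X)-\sqrt{4\vol(X)k}$, and for these domains $e_k$ tends to $-\frac12(a(\Omega)+b(\Omega))$, which is minus half the Ruelle invariant \cite{hut,wor}. Wormleighton \cite{wor} proved that $e_k=O(1)$ for all convex and concave toric domains and related the bounds to a canonical class. Cristofaro-Gardiner--Magill--McDuff \cite{cmm} showed that the $e_k$ detect the affine perimeter of any convex toric domain. All three papers use the sub-leading term to obstruct volume-filling embeddings.

It is therefore natural to expect a perimeter term in $N(rX)$. Our main theorem says that there is none.

\begin{ithm}[\S\ref{sec:ball}--\ref{sec:targets}]\label{thm:main}
Let $X$ be a compact connected symplectic $4$-manifold, possibly with smooth boundary, or a convex toric domain. For each $a\geq1$,
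$$N_a(rX)=\frac{\vol(X)}{a}\,r^2-O\big(r^{6/7}\log^3r\big)\qquad(r\to\infty).$$
For a concave toric domain the same formula holds with error $o(r)$.
\end{ithm}

The upper bound is the volume constraint, so the content of the theorem is a construction. Applying it to the ball gives the following.

\begin{icor}
The infimal capacity of a $4$-ball containing $N$ disjoint unit cubes is $\sqrt{2N}+O(N^{-1/16})$.
\end{icor}

The lattice packing needs capacity at least $\sqrt{2N}+\frac12$. The boundary term also vanishes in higher dimensions.

\begin{ithm}[\S\ref{sec:high}]\label{thm:high}
Let $X$ be an ellipsoid, or a closed connected symplectic manifold with rational symplectic class, of dimension $2n\geq6$. Then
$$N(rX)=\vol(X)r^n-O(r^{n-1-\varepsilon_n}),\qquad\varepsilon_n=\min\{\tfrac1{80},\tfrac1{10n}\}.$$
\end{ithm}

The closest earlier phenomenon that we know concerns Lagrangians. Hind--Kerman \cite{hk} and Hicks--Mak \cite{hm} found integral Lagrangian tori in polydisks that miss all the integral toric fibres; see also \cite{fai}. Those constructions place a set of zero volume between the fibres. Here almost all of the volume is occupied, and the whole packing has to move.

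The idea of the proof is as follows. We stack the cubes along a helix that winds around the long axis of a thin ellipsoid, so that almost all of the wasted volume lies in very thin plates between consecutive turns. Each plate lets us push everything below it upwards by a small Hamiltonian shear. The edges of the plates equidistribute in the angular direction, and this lets us arrange that the shears over many turns add up to an exact translation. The waste is thereby collected at the bottom of the ellipsoid, where it can be cut off.

\subsection{Algebraic perspective}\label{sec:alg}

Since the work of McDuff--Polterovich \cite{mp}, packing problems in dimension four have been compared with positivity of divisors. The identification of ECH capacities with algebraic capacities in \cite{wor} belongs to this programme. For balls, K\"ahler packings are measured by Seshadri constants \cite{eck,wn}. Nagata's conjecture, whose proof appeared in 2026 \cite{nag,tev}, says in this language that K\"ahler and symplectic packings of $\pr^2$ by $N\geq9$ equal balls are equally efficient.

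To pose the same question for cubes we use Witt Nystr\"om's notion of one K\"ahler manifold fitting into another \cite{wn}. Let
$$\omega_\square=\frac{i}{2\pi}\partial\bar\partial\sum_{k=1}^n\log(1+|z_k|^2),$$
so that $(\C^n,\lambda\omega_\square)$ is symplectomorphic to the open cube of size $\lambda$. Let $Y$ be a projective manifold of dimension $n$ with an ample line bundle $L$. We say that $(Y,L)$ has a \emph{K\"ahler packing by $N$ cubes of size $\lambda$} if for every bounded open $U\subset\C^n$ there are a K\"ahler form $\omega\in c_1(L)$ and holomorphic embeddings $f_1,\dots,f_N\colon U\to Y$ with disjoint images and $f_i^*\omega=\lambda\omega_\square$.

In this category the perimeter term is an obstruction.

\begin{ithm}[\S\ref{sec:kahler}]\label{thm:kahler}
If $(Y,L)$ has a K\"ahler packing by $N$ cubes of size $\lambda>1$, then $N\leq h^0(Y,K_Y+L)$. For $(\pr^2,\mathcal O(c))$ with $c\geq3$, the bound $\binom{c-1}{2}$ is attained for some $\lambda>1$.
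\end{ithm}

By Riemann--Roch and Kodaira vanishing,
$$h^0(K_Y+rL)=\frac{L^n}{n!}\,r^n+\frac{K_Y\cdot L^{n-1}}{2(n-1)!}\,r^{n-1}+O(r^{n-2}).$$
An embedding of closed unit cubes extends to slightly larger cubes. Theorems \ref{thm:main}, \ref{thm:high} and \ref{thm:kahler} thus have the following consequence.

\begin{icor}
Suppose that $n\geq2$ and $K_Y\cdot L^{n-1}<0$, and let $\omega\in c_1(L)$ be a K\"ahler form. For every large integer $r$ there are $N$ and $\lambda>1$ such that $N$ disjoint cubes of size $\lambda$ embed symplectically in $(Y,r\omega)$, while $(Y,rL)$ has no K\"ahler packing by $N$ cubes of size $\lambda$.
\end{icor}

This applies to $\pr^2$, to all smooth projective toric surfaces, and to the surface of any smooth polarised Looijenga pair. For $(\pr^2,\mathcal O(c))$ the symplectic count exceeds the K\"ahler count by $\frac32c+o(c)$.

\section{Helical packings}

Throughout this section $a\geq1$ is fixed, and implied constants may depend on it.

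\subsection{Shears and plates}

Let $(\Sigma,\omega_\Sigma)$ be a surface with an area form, and set
$$W=\R\times(0,a)\times\Sigma,\qquad\omega=dx\wedge d\theta+\omega_\Sigma.$$
For $H\in C_c^\infty(\Sigma)$ let $\psi_H^\theta$ be the flow of the vector field $V$ with $\iota_V\omega_\Sigma=dH$. The \emph{shear}
$$\sigma_H(x,\theta,z)=\big(x+H(z),\,\theta,\,\psi_H^\theta(z)\big)$$
is a symplectomorphism of $W$, since $\sigma_H^*\omega=\omega+dH\wedge d\theta+d\theta\wedge dH$. This is the suspension map used in symplectic folding \cite{lm} and in the study of subgraphs of Hamiltonians \cite{edt}.

A \emph{plate} is a triple $(x^-,x^+,H)$ with $0\leq x^-<x^+$ and $0\leq H\leq x^+-x^-$. Its \emph{body} is $[x^-,x^+]\times(0,a)\times\supp H$. A sequence of plates $(x_m^-,x_m^+,H_m)$, $1\leq m\leq p$, is \emph{stacked} if $x_m^+<x_{m'}^-$ whenever $m<m'$ and $\supp H_m\cap\supp H_{m'}\neq\emptyset$. Its \emph{floor} is the function $F\geq0$ defined by
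$$\sigma_{H_p}\circ\dots\circ\sigma_{H_1}\big(\{x>0\}\big)=\{x>F(\theta,z)\}.$$

\begin{lemma}\label{lem:push}
Let $Z\subseteq\{x>0\}$ be open and disjoint from the bodies of a stacked sequence of plates with floor $F$. Then there is a symplectic embedding $\Phi\colon Z\to\{x>F\}$ that moves each point by a composition of some of the $\sigma_{H_m}$. Each point $(x,\theta,z)\in\Phi(Z)$ either lies in $Z$, or satisfies $z\in\supp H_m$ and $x<x_m^+$ for some $m$.
\end{lemma}

\begin{proof}
On the complement of the $m$th body, define $\Phi_m$ to be $\sigma_{H_m}$ where $x<x_m^-$, and the identity where $x>x_m^+$ or $z\notin\supp H_m$. These definitions agree on overlaps. The flow of $H_m$ preserves $\supp H_m$, and $\sigma_{H_m}$ maps $\{x<x_m^-\}$ into $\{x<x_m^+\}$. So $\Phi_m$ is a symplectic embedding.

Put $Z_0=Z$ and $Z_m=\Phi_m(Z_{m-1})$, and let $F_m$ be the floor of the first $m$ plates. We prove the following by induction on $m$:
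\begin{enumerate}
\item[(i)] $Z_m\subseteq\{x>F_m\}$;
\item[(ii)] for $m'>m$, the set $Z_m$ misses the $m'$th body, and $F_m\leq x_{m'}^-$ over $\supp H_{m'}$.
\end{enumerate}
Both hold for $m=0$. Assume them for $m-1$, so that $Z_m$ is defined. Nothing changes away from $\supp H_m$. Over $\supp H_m$ we have $F_m\leq x_m^-+\max H_m\leq x_m^+$. Points below the $m$th body are moved by $\sigma_{H_m}$ and so land above $F_m$, and points above that body have $x>x_m^+\geq F_m$. This gives (i). The moved points and the modified part of the floor lie in $\{x\leq x_m^+\}$, so (ii) follows from the stacking condition.

Now take $\Phi=\Phi_p\circ\dots\circ\Phi_1$.
\end{proof}

The lemma already beats the lattice packing with three cubes.

\begin{example}
Let $\Sigma$ be an open disc of area $s\in(\frac32,2)$, cut into three equal sectors. Choose a closed disc $D_i\subset\Sigma$ of area $1$ missing the $i$th closed sector. Since $D_1\cap D_2\cap D_3=\emptyset$, there are $\rho_i\geq0$, compactly supported in $\Sigma\setminus D_i$, with $\sum\rho_i=1$ near $\bigcup D_i$.

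Apply Lemma \ref{lem:push} with $a=1$ to the cubes $(i-1,i)\times(0,1)\times D_i^\circ$ and the plates $(i-\frac23,i-\frac13,\varepsilon\rho_i)$. Points move by $O(\varepsilon)$, and $F=\varepsilon\sum\rho_i+O(\varepsilon^2)$. For small $\varepsilon$ the cubes therefore land in $\{\varepsilon/2<x<3\}$. So three open unit cubes embed in $P(3-\varepsilon/2,s)$, whose moment rectangle contains only two lattice squares.
\end{example}

\subsection{The helix}\label{sec:helix}

From now on $\Sigma=(0,\infty)\times\R/\Z$, with coordinates $(I,\phi)$ and area form $dI\wedge d\phi$. Given a large number $c$, let $q=\lceil c^{2/7}\rceil$, choose a prime $Q\in[q^2,2q^2]$, and define $M$ and $S>0$ by
\begin{equation}\label{eq:par}
M=\frac{2q}{Q}\in\Big[\frac1q,\frac2q\Big],\qquad\frac{aS^2}{M}=c^2-q^3\log^3q.
\end{equation}
Then $S$ is of order $q^3$. All inequalities below are asserted for $c$ sufficiently large. Put
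$$s(u)=S-Mu,\qquad\Theta(u)=\int_0^us,\qquad\Lambda(u)=\int_0^u\frac3s=\frac3M\log\frac S{s(u)},$$
and define $T$ by $s(T)=10$. The variable $u\in[0,T]$ counts turns of the helix, and $s(u)$ is the number of polydisks per turn.

Let $N=\lfloor\Theta(T)\rfloor$, and let $u_n=\Theta^{-1}(n)$ for $0\leq n\leq N$. Define the nondecreasing step function
$$t(u)=u_n+\Lambda(u_n),\qquad n=\lfloor\Theta(u)\rfloor.$$
Here $0\leq u-u_n<1/s(u)$ and $1+\Lambda'\leq2$, so
\begin{equation}\label{eq:round}
0\leq u+\Lambda(u)-t(u)\leq2/s(u).
\end{equation}
For $0\leq u\leq T-1$ the gap between consecutive turns is $\gamma(u)=t(u+1)-t(u)-1$. By \eqref{eq:round},
\begin{equation}\label{eq:gap}
0<\frac3{s(u)}-\frac2{s(u+1)}\leq\gamma(u)\leq\frac3{s(u+1)}+\frac2{s(u)}\leq\frac6{s(u)}.
\end{equation}

For $0\leq n<N$ let $P_n\subset W$ be the set on which
$$t(u_n)<x<t(u_n)+1,\qquad0<I<\frac1{u_{n+1}-u_n},\qquad\phi\in(u_n,u_{n+1})\bmod1.$$
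It is a product of open rectangles of areas $a$ and $1$, and so is symplectomorphic to the interior of $P(1,a)$. Over a given angle $\phi$, the $P_n$ occupy intervals $t(u)<x<t(u)+1$ for distinct lifts $u\in\phi+\Z$. They are therefore disjoint, by \eqref{eq:gap}. We call $Z=\bigcup P_n$ the \emph{helix}. The number of its components is
\begin{equation}\label{eq:count}
N\geq\frac{S^2-100}{2M}-1=\frac{c^2}{2a}-O(q^3\log^3q).
\end{equation}

Define the \emph{ceiling}
$$g(I)=\frac{S-I}M+\frac3M\log\frac S{\max\{I,10\}}+1.$$
From the formulas for $s$ and $\Lambda$ we get
\begin{equation}\label{eq:ceil}
t(u)+1\leq g(I)\qquad\text{whenever $u\in[0,T]$ and $I<s(u)$.}
\end{equation}
Since $1/(u_{n+1}-u_n)\leq s(u_n)$, it follows that $Z\subseteq\{I<S,\ 0<x<g(I)\}$.

The logarithmic term in $g$ accounts for a volume of order $S/M$, which is far larger than $c$. We will raise the floor by almost exactly this term.

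\subsection{Equidistribution of the edges}

The function $\gamma$ jumps only where $\Theta(u)$ or $\Theta(u+1)$ is an integer. We need to know that these jumps do not accumulate over any one angle. Write $\|\cdot\|$ for the distance to $\Z$, and call $u$ \emph{exceptional} if one of
$$\|\Theta(u)\|,\qquad\|\Theta(u+1)\|,\qquad\|u/Q\|$$
is at most $1/q$.

\begin{lemma}\label{lem:weyl}
There is an absolute constant $C_1\geq1$ such that, for every $u$, at most $\nu:=C_1q\sqrt{\log q}$ of the numbers $u,u+1,\dots,u+Q-1$ are exceptional.
\end{lemma}

\begin{proof}
The third condition accounts for at most $2Q/q+2=O(q)$ of them. We have
$$\Theta(u+i)=\Theta(u)+s(u)i-\frac qQi^2.$$
So it suffices to bound the number of $0\leq i<Q$ with $\|p(i)\|\leq1/q$, for an arbitrary real quadratic polynomial $p$ with leading coefficient $-q/Q$.

Let $E_k=\sum_{i=0}^{Q-1}\exp(2\pi\sqrt{-1}\,kp(i))$. For $0<k<q$ the prime $Q$ does not divide $2kq$. Weyl differencing therefore gives
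$$|E_k|^2\leq Q+\sum_{l=1}^{Q-1}\frac1{\|2kql/Q\|}=O(Q\log Q).$$
The Fej\'er kernel of order $D=\lfloor q/2\rfloor$ is nonnegative, and it is at least $4D/\pi^2$ within $1/q$ of $\Z$. Summing it over the values $p(i)$ bounds the number in question by
$$\frac{\pi^2}{4D}\Big(Q+2\sum_{k=1}^{D-1}|E_k|\Big)=O\big(q\sqrt{\log q}\big).\qedhere$$
\end{proof}

We set
$$\eta=\frac\nu Q=O\Big(\frac{\sqrt{\log q}}q\Big),\qquad\alpha=60aq\nu+2=O\big(q^2\sqrt{\log q}\big),$$
and note that $M(Q+1)\leq\alpha\leq S$.

\subsection{Plates for the helix}\label{sec:plates}

For $j\geq0$ let $s_j=s((j+1)Q+1)$. We call $J_j=[jQ,(j+1)Q)$ a \emph{window} if $s_j\geq3\alpha$. In that case $(j+1)Q+1<T$, and $s_j\leq s\leq2s_j$ on $[jQ,(j+1)Q+1]$. Put
$$\Delta_j=\Lambda((j+1)Q)-\Lambda(jQ)\geq\frac{3Q}{2s_j}.$$
Let $\mathcal E$ be the finite set of $u\in[0,T-1]$ for which $\Theta(u)$, $\Theta(u+1)$ or $u/Q$ is an integer. For a fixed window, $\sum_\phi$ denotes the sum over the $Q$ lifts of the angle $\phi$ to that window.

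\begin{lemma}\label{lem:h}
On each window $J_j$ there is a smooth function $h$, vanishing near $\mathcal E$, such that $0\leq h\leq\gamma$ and, for every $\phi$,
$$\sum\nolimits_\phi h=(1-6\eta)\Delta_j,\qquad\sum\nolimits_\phi|h'|\leq60q\nu.$$
\end{lemma}

\begin{proof}
Choose a smooth $1$-periodic function $b\colon\R\to[0,1]$ that vanishes near $\Z$, equals $1$ where $\|\cdot\|\geq1/q$, and has $|b'|\leq2q$. Set
$$\rho(u)=\gamma(u)\,b(\Theta(u))\,b(\Theta(u+1))\,b(u/Q).$$
This is smooth because $\gamma$ is locally constant off $\mathcal E$. At non-exceptional points $\rho=\gamma$ and $\rho'=0$. Everywhere,
$$|\rho'(u)|\leq\frac6{s(u)}\cdot2q\Big(2s(u)+\frac1Q\Big)\leq30q.$$
So Lemma \ref{lem:weyl} gives $\sum_\phi|\rho'|\leq30q\nu$.

The function $G(\phi)=\sum_\phi\rho$ is smooth on $\R/\Z$, since $\rho$ vanishes near the ends of the window. Let $v\in[jQ,jQ+1)$ be the first lift of $\phi$. The gaps telescope, so \eqref{eq:round} and the convexity of $\Lambda$ give
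$$\sum\nolimits_\phi\gamma=t(v+Q)-t(v)-Q\geq\Lambda(v+Q)-\Lambda(v)-\frac2{s_j}\geq\Delta_j-\frac2{s_j}.$$
Discarding the exceptional lifts and using \eqref{eq:gap}, we obtain
$$G(\phi)\geq\Delta_j-\frac{2+6\nu}{s_j}\geq\Delta_j-\frac{8\eta Q}{s_j}\geq(1-6\eta)\Delta_j>0.$$
Take $h(u)=(1-6\eta)\Delta_j\,\rho(u)/G(u\bmod1)$. Then $0\leq h\leq\rho\leq\gamma$, the sum $\sum_\phi h$ has the required value, and
$$\sum\nolimits_\phi|h'|\leq\sum\nolimits_\phi|\rho'|+|G'(\phi)|\leq60q\nu.\qedhere$$
\end{proof}

Removing $\mathcal E$ cuts the union of the windows into open intervals $K_1<K_2<\dots<K_p$, each of length at most $\frac1{10}$. On each of them $t(u)$ and $t(u+1)$ are constant. For each window let $k_j=\lfloor s_j/\alpha\rfloor\geq3$. Choose a smooth function $\chi_j$ with values in $[0,1]$, compactly supported in $(0,k_j\alpha)$ and equal to $1$ on $[1,k_j\alpha-1]$. For $K_m\subset J_j$ and $u\in K_m$ define
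$$x_m^-=t(u)+1,\qquad x_m^+=t(u+1),\qquad H_m(I,u\bmod1)=\chi_j(I)h(u),$$
and let $H_m=0$ at all other angles.

These triples are plates, because $0\leq h\leq\gamma$. Their bodies lie in the gaps of the helix and so miss $Z$. If $m<m'$ and the two supports meet, then $K_{m'}$ contains $u+i$ for some $u\in K_m$ and some integer $i\geq1$. Hence $x_{m'}^-\geq t(u+1)+1>x_m^+$, and the plates are stacked.

\begin{prop}\label{prop:floor}
The floor of this sequence satisfies
$$F(\theta,I,\phi)\geq(1-6\eta)\frac3M\log\frac S{I+3\alpha}\qquad\text{for all $I\geq\alpha$.}$$
\end{prop}

\begin{proof}
Let $\Psi_j$ be the composition, in order, of the shears belonging to the window $J_j$. Along a trajectory on which $\chi_j\equiv1$, the shear of $H_m$ is
$$(x,\theta,I,u\bmod1)\longmapsto\big(x+h(u),\,\theta,\,I+\theta h'(u),\,u\bmod1\big),\qquad u\in K_m.$$
Consider a point with $\alpha\leq I\leq(k_j-1)\alpha$. As long as it stays where $\chi_j\equiv1$, its angle $\phi$ is constant and its $I$-coordinate moves by at most $a\sum_\phi|h'|\leq\alpha-2$ in total. So it never leaves that region. Since $\sum_\phi h$ is independent of $\phi$, we have $\sum_\phi h'=0$. Therefore
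\begin{equation}\label{eq:translation}
\Psi_j(x,\theta,I,\phi)=\big(x+(1-6\eta)\Delta_j,\,\theta,\,I,\,\phi\big)\qquad\text{for }\alpha\leq I\leq(k_j-1)\alpha.
\end{equation}
Moreover, $\Psi_j$ is the identity for $I\geq k_j\alpha$, and it never decreases $x$.

For each $\theta$, the diffeomorphism of $\Sigma$ induced by $\Psi_j$ thus fixes every circle $\{I=i\alpha\}$ with $i\geq1$. It therefore preserves every annulus $A_i=\{i\alpha\leq I\leq(i+1)\alpha\}$ with $i\geq1$. It follows from \eqref{eq:translation} that, over $A_i$,
$$F\geq(1-6\eta)\sum_{j:\,k_j\geq i+2}\Delta_j.$$

Let $(I,\phi)\in A_i$. If $I+3\alpha\geq S$, the claim follows from $F\geq0$. Otherwise define $v>0$ by $s(v)=I+3\alpha$. Each $j\geq0$ with $jQ\leq v$ has
$$s_j\geq s(v)-M(Q+1)\geq(i+2)\alpha.$$
So $J_j$ is a window and it contributes to the sum. These windows cover $[0,v]$, whence $F\geq(1-6\eta)\Lambda(v)$, which is the claim.
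\end{proof}

\section{Sub-leading asymptotics of packing numbers}

\subsection{The ball}\label{sec:ball}

We use three known facts about a concave toric domain $X_\Delta$ with weight sequence $(a_i)$.

\begin{enumerate}
\item[(a)] The open balls of capacities $a_i$ embed disjointly in $X_\Delta$, and $\sum a_i^2=2\vol(X_\Delta)$. The largest weight is the size of the largest standard triangle contained in $\Delta$ \cite{ccfhr}. Also $\sum a_i<\infty$ \cite[Lem.~3.6]{hut}.
\item[(b)] $c_k(X_\Delta)=\sup\{\sum a_id_i:d_i\in\Z_{\geq0},\ \sum d_i(d_i+1)\leq2k\}$ \cite{ccfhr}.
\item[(c)] The interior of $X_\Delta$ embeds in the interior of a convex toric domain $X_\Omega$ if and only if $c_k(X_\Delta)\leq c_k(X_\Omega)$ for all $k$ \cite{cri}.
\end{enumerate}

The next lemma is a standard consequence, along the lines of Biran's argument.

\begin{lemma}\label{lem:fill}
If $2\vol(X_\Delta)\leq c^2$ and every weight is at most $c/3$, then the interior of $X_\Delta$ embeds in $B(c)$.
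\end{lemma}

\begin{proof}
We have $c_k(B(c))=cd$, where $d$ is the least nonnegative integer with $d(d+3)\geq2k$. Suppose that $\sum d_i(d_i+1)\leq d(d+3)$. If $\sum d_i\leq3d$, then $\sum a_id_i\leq cd$ by the bound on the weights. Otherwise $\sum d_i^2\leq d^2$, and the Cauchy--Schwarz inequality gives the same conclusion. Now apply (b) and (c).
\end{proof}

\begin{thm}\label{thm:ball}
$N_a(B(c))\geq\dfrac{c^2}{2a}-O\big(c^{6/7}\log^3c\big)$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:push} to the helix $Z$ and the plates of \S\ref{sec:plates}. If $u\in K_m\subset J_j$, then on $\supp H_m$ we have $I<s_j\leq s(u+1)$. So $x_m^+<g(I)$ there, by \eqref{eq:ceil}. Hence
$$\Phi(Z)\subseteq\{I<S,\ F<x<g(I)\}.$$

Write $\ell=\log S$ and set
$$f(I)=\frac3M\Big((1-6\eta)\log\frac S{I+3\alpha}-\frac{2\alpha\ell}{I+\alpha}\Big).$$
We have $f\leq0$ for $I\leq\alpha$, so Proposition \ref{prop:floor} gives $F\geq f(I)$ everywhere. Next,
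$$\log\frac{I+3\alpha}{\max\{I,10\}}\leq\frac{2\alpha\ell}{I+\alpha},$$
because the left side is at most $\ell$ for $I\leq\alpha$ and at most $3\alpha/I$ for $I\geq\alpha$. Consequently
$$g(I)-f(I)\leq y(I):=\frac{S-I}M+1+\frac{18\eta\ell}M+\frac{12\alpha\ell}{M(I+\alpha)}.$$
The function $y$ is convex, with $y'\leq-1/M$ and $0<y(S)=O(\log^{3/2}q)$. It therefore vanishes at some $S'\in(S,S+1)$, and
\begin{equation}\label{eq:area}
\int_0^{S'}y\,dI\leq\frac{S^2}{2M}+O\Big(S+\frac{S\eta\ell}M+\frac{\alpha\ell^2}M\Big)=\frac{S^2}{2M}+O\big(q^3\log^{5/2}q\big).
\end{equation}

The symplectomorphism
$$(x,\theta,I,\phi)\longmapsto\big(x-f(I),\,\theta,\,I,\,\phi+\theta f'(I)\big)$$
of $W$ takes $\Phi(Z)$ into $\{0<x<y(I)\}$. Follow it by the symplectic embedding
$$(x,\theta,I,\phi)\longmapsto\big(\sqrt{ax/\pi}\,e^{2\pi i\theta/a},\ \sqrt{I/\pi}\,e^{2\pi i\phi}\big)\in\C^2.$$
This embeds $Z$ in the interior of the concave toric domain $X_\Delta$ with
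$$\Delta=\{(\mu_1,\mu_2):0\leq\mu_2\leq S',\ 0\leq\mu_1\leq ay(\mu_2)\}.$$
By \eqref{eq:par} and \eqref{eq:area}, $2\vol(X_\Delta)\leq c^2$. Every weight of $X_\Delta$ is at most $S'=O(c^{6/7})$, and so at most $c/3$. Lemma \ref{lem:fill} now embeds $N$ disjoint open copies of $P(1,a)$ in $B(c)$.

After rescaling, $N$ closed copies embed in the interior of $B(c')$ for any $c'>c$. The theorem follows from \eqref{eq:count}, since $q^3=O(c^{6/7})$.
\end{proof}

In particular there is a constant $C_a$ such that
\begin{equation}\label{eq:uniform}
0\leq\frac{c^2}{2a}-N_a(B(c))\leq C_a\min\{c^2,c^{7/8}\}\qquad\text{for all $c>0$.}
\end{equation}

\subsection{General targets in dimension four}\label{sec:targets}

We say that $X'$ \emph{fully fills} $X$ if the two have the same volume and $\lambda X'$ embeds in the interior of $X$ for every $\lambda<1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
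Suppose first that $X$ is fully filled by finitely many disjoint balls. Then the result follows by applying Theorem \ref{thm:ball} to each ball. Every compact connected symplectic $4$-manifold with smooth or empty boundary has this property, by \cite[Thm.~A]{edt}.

A convex toric domain $X$ of volume $V$ has it too. By \cite{wor} there is $C\geq0$ with $c_k(X)\geq\sqrt{4Vk}-C$ for all $k$. So for $k\geq1$,
$$4Vk\leq c_k(X)^2+C'c_k(X),\qquad C'=2C+C^2/c_1(X).$$
Choose an integer $p$ with $\sqrt{2Vp}\geq C'$, and put $w=\sqrt{2V/p}$, so that $pw\geq C'$. The ellipsoid $E=E(w,pw)$ has volume $V$, and its weight sequence consists of $p$ copies of $w$. By (b) and the Cauchy--Schwarz inequality,
$$c_k(E)^2+pw\,c_k(E)\leq2pw^2k=4Vk.$$
Thus $c_k(E)\leq c_k(X)$ for all $k$. By (a) and (c), $X$ is fully filled by $p$ equal balls.

Finally let $X$ be a concave toric domain with weights $a_i$. By (a) and \eqref{eq:uniform},
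$$0\leq\frac1r\Big(\frac{\vol(X)}ar^2-N_a(rX)\Big)\leq C_a\sum_i\min\{ra_i^2,\ r^{-1/8}a_i^{7/8}\}.$$
The $i$th summand is at most $a_i$, and it tends to zero as $r\to\infty$. Since $\sum a_i<\infty$, the sum tends to zero by dominated convergence.
\end{proof}

\subsection{Higher dimensions}\label{sec:high}

We use two results recorded by Buse--Hind \cite[Thms.~1.1 and 1.3]{bh}. First, any given ellipsoid is fully filled by every ellipsoid of the same volume whose ratio of largest to smallest width is sufficiently large. Second, by work of Biran and Opshtein, every closed connected rational symplectic manifold is fully filled by an ellipsoid.

\begin{proof}[Proof of Theorem \ref{thm:high}]
Define $c$ by $c^n=n!\vol(rX)$, and put
$$m=\lceil c^{1/10}\rceil,\qquad w=c\,m^{-(n-1)/n},\qquad A=mw=c\,m^{1/n}.$$
For large $r$ the ellipsoid $E=E(w,A,\dots,A)$ fully fills $rX$, so it suffices to pack $E$.

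Let $k=(k_3,\dots,k_n)\in\Z_{>0}^{n-2}$ have $|k|=\sum k_i<A$, and set $\tau_k=1-|k|/A$. The product of the annuli $\{k_i-1<\pi|z_i|^2<k_i\}$ contains an open unit cube of dimension $2n-4$. The ellipsoid $E$ contains the product of this set with $E(\tau_kw,m\tau_kw)$, and the latter contains $m$ disjoint open balls of capacity $\tau_kw$. By \eqref{eq:uniform}, $E$ contains at least
$$m\sum_k\Big(\frac{\tau_k^2w^2}2-O(w^{7/8})\Big)$$
disjoint open unit cubes.

There are at most $A^{n-2}$ indices $k$. Comparison with an integral gives
$$\sum_k\tau_k^2\geq\Big(1-\frac{n-2}A\Big)^n\,\frac{2A^{n-2}}{n!}.$$
Since $mw^2A^{n-2}=c^n$, the number of cubes is at least
$$\frac{c^n}{n!}\Big(1-O(A^{-1})-O(w^{-9/8})\Big).$$
We have $A\geq c^{1+1/(10n)}$ and $w\geq c/m\geq\frac12c^{9/10}$, so the relative error is $O(c^{-1-\varepsilon_n})$. As before, passing to closed cubes changes $r$ by an arbitrarily small amount.
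\end{proof}

\subsection{Upper bound for K\"ahler packings}\label{sec:kahler}

We use H\"ormander's estimate \cite[Ch.~VIII]{dem} in the following form. Let $L$ carry a smooth Hermitian metric whose Chern form is a K\"ahler form $\omega$. Then every $\bar\partial$-closed $L$-valued $(n,1)$-form $v$ equals $\bar\partial u$ for some $u$ with $\|u\|\leq C_n\|v\|_\omega$, where $C_n$ depends only on $n$. The $L^2$-norm of an $L$-valued $(n,0)$-form does not depend on $\omega$. The proof below produces one peak section of $K_Y+L$ for each cube.

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $\varphi=\lambda\sum_k\log(1+|z_k|^2)$, and choose $\varepsilon>0$ with $\lambda':=(1-\varepsilon)\lambda>1$.

We first add curvature where the sections will be cut off. Given a large $R$, let $\psi$ be a regularised maximum of $\varphi$ and
$$C_R+\frac\lambda2\log\Big(1+\frac{|z|^2}{R^2}\Big).$$
Here $C_R$ is so large that $\psi$ equals the second function on $\{|z|\leq2R\}$. Since $\varphi\geq\lambda\log(1+|z|^2)$, we have $\psi=\varphi$ outside a compact set. Put $\tilde\varphi=(1-\varepsilon)\varphi+\varepsilon\psi$. This function is smooth and strictly plurisubharmonic.

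Take a K\"ahler packing $(\omega,f_1,\dots,f_N)$ for an open ball $U$ containing $\{|z|\leq2R\}$ and the support of $\tilde\varphi-\varphi$. Choose a metric on $L$ with Chern form $\omega$. Over $f_i(U)$ there is a holomorphic frame $e_i$ of $L$ with $|e_i|^2=e^{-\varphi}$. Replace $\varphi$ by $\tilde\varphi$ in each of these charts. The result is a smooth metric on $L$ whose Chern form $\tilde\omega$ is K\"ahler.

On $\{|z|\leq2R\}$ the following hold, with constants independent of $R$:
\begin{itemize}
\item $e^{-\tilde\varphi}$ is comparable to $e^{-\varepsilon C_R}\mu$, where $\mu=\prod_k(1+|z_k|^2)^{-\lambda'}$;
\item $\tilde\omega$ is at least a constant times $R^{-2}$ times the Euclidean form.
\end{itemize}
Fix a cutoff function $\chi$ equal to $1$ on $[0,1]$ and supported in $[0,2)$. Define
$$\xi_i=\chi(|z|/R)\,dz_1\wedge\dots\wedge dz_n\otimes e_i$$
on $f_i(U)$, and extend it by zero. By the second property, the $\tilde\omega$-norm of $\bar\partial\chi(|z|/R)$ is bounded independently of $R$. Hence
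$$\frac{\|\bar\partial\xi_i\|_{\tilde\omega}^2}{\|\xi_i\|^2}\leq C\,\frac{\int_{|z|\geq R}\mu}{\int_{|z|\leq R}\mu}.$$
This tends to zero as $R\to\infty$, because $\lambda'>1$ makes $\mu$ integrable on $\C^n$.

Solve $\bar\partial u_i=\bar\partial\xi_i$ by H\"ormander's estimate. For large $R$ we have $\|u_i\|<N^{-1/2}\|\xi_i\|$. The $\xi_i$ have disjoint supports and so are orthogonal. It follows that the holomorphic sections $\xi_i-u_i$ of $K_Y+L$ are linearly independent, which proves the bound.

For sharpness, let $l_1,\dots,l_{c-1}$ be linear forms defining lines in general position in $\pr^2$, and let $1<\lambda<c/(c-1)$. In homogeneous coordinates $\zeta$, the potential
$$\lambda\sum_{i=1}^{c-1}\log\big(|l_i(\zeta)|^2+\delta^2|\zeta|^2\big)+\big(c-\lambda(c-1)\big)\log|\zeta|^2$$
defines a K\"ahler form in $c_1(\mathcal O(c))$ for each $\delta>0$. Near the point $l_i=l_j=0$ take an affine chart with $|\zeta|=1$ at that point, and put $l_i=\delta z_1$ and $l_j=\delta z_2$. As $\delta\to0$ the potential converges in $C^\infty_{\mathrm{loc}}(\C^2)$ to $\varphi$, up to additive constants. For small $\delta$ we can subtract a cutoff of the difference, keeping the form K\"ahler and making it equal to $\lambda\omega_\square$ on any prescribed bounded set. Doing so at all $\binom{c-1}2$ intersection points gives the packing.
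\end{proof}

\subsection{Outlook}

Theorem \ref{thm:main} settles the term of order $r$, but not the true size of the error. We have no reason to think that the exponent $6/7$ is optimal. It comes from balancing the three error terms in \eqref{eq:area}, which arise respectively from the outer surface of the helix, from smoothing the edges of the plates, and from the radial cutoffs. In particular, we do not decide whether finitely many equal cubes can fully fill a $4$-ball.

The construction also uses in an essential way that the polydisks are numerous and disconnected, since the height $t(u)$ jumps from each one to the next. It would be interesting to know how fast $a$ may grow with $r$ before a boundary term reappears in $N_a(rX)$.

\end{document}
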